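\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ex}{Ex}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\su}{\mathsf u}
\newcommand{\sN}{\mathsf N}
\newcommand{\BB}{\mathfrak B}
\newcommand{\KK}{\mathcal K}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1. #2}}

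\title[Flux penetration in a randomly pinned superconductor]{Flux penetration in the pinned three-dimensional Ginzburg--Landau model: Disorder changes the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional magnetic Ginzburg--Landau functional with a stationary random pinning term, in an ellipsoid of size $L$ and an applied field of intensity $\lambda|\log\ep|$. As $\ep\to0$ and $L\to\infty$, at any relative rate, the normalized induction of minimizers converges to a deterministic function of $\lambda$. It vanishes exactly up to a value $\lambda_c$ given by an isoflux problem for a first-passage percolation norm. In a clean sample it then grows linearly, and in a periodic one linearly up to a logarithm. We prove that arbitrarily weak point disorder destroys this law: the induction is at most $(\lambda-\lambda_c)^{5/3-o(1)}$, on any stationary background. On a constant or periodic background it is at least $(\lambda-\lambda_c)^{5+o(1)}$. In particular, the susceptibility no longer jumps at the onset of the mixed phase.
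\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem and brief state of the art}
A type-II superconductor expels a weak magnetic field and admits a stronger one in the form of vortex filaments. Two questions arise about the effect of impurities on this transition: where does it take place, and does it remain a transition of the same kind? This paper is mainly about the second question.

We work with the functional
\begin{equation}\label{GL}
GL_\ep(\su,A)=\frac12\int_{\Omega_L}|\nabla_A\su|^2+\frac1{2\ep^2}\big(a(x)-|\su|^2\big)^2+\frac12\int_{\R^3}|\curl A-H_\ex|^2 .
\end{equation}
Lengths are measured in units of the penetration depth, the sample is $\Omega_L=L\Omega$, and $\ep$ is the inverse of the Ginzburg--Landau parameter. The unknowns are the order parameter $\su\in H^1(\Omega_L,\C)$ and the potential $A\in H^1_{\mathrm{loc}}(\R^3,\R^3)$, and $\nabla_A=\nabla-iA$. The pinning term $a$ takes values in $[b,1]$, where $b>0$. The supercurrent and the vorticity are
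$$
j(\su,A)=(i\su,\nabla_A\su),\qquad \mu(\su,A)=\curl j(\su,A)+\curl A .
$$
Throughout, $\La=|\log\ep|$.

For a sample of fixed size, much is known about the first question. When $a\equiv1$, Baldo, Jerrard, Orlandi, and Soner \cite{BJOS1,BJOS2} derived a mean-field model for fields of order $\La$, and the leading order of the first critical field $H_{c_1}$. Finer expansions, in terms of the \emph{isoflux problem}, are given in \cite{R1,RSS1,RSS2}. With pinning, D\'iaz-Vera and Rom\'an \cite{DR} bounded $H_{c_1}$ from below by means of a weighted isoflux problem, and Rom\'an \cite{R2} proved a matching upper bound under assumptions on the almost optimal curves; see also \cite{DRY,R3}. The paper \cite{R2}, which is our starting point, leaves open the homogenization phenomena expected when the pinning term oscillates many times across the sample. Known results on oscillating pinning include \cite{ASS,ABCDP} in two dimensions, and \cite{DRS} for oscillations faster than $\ep$, which average out.

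The second question belongs to the thermodynamic limit $L\to\infty$. Nattermann and Lipowsky \cite{NL} predicted that point disorder changes the law by which the induction grows above $H_{c_1}$. A filament lowers its energy by wandering through the impurities, and it loses part of this gain when it has to share space with others. The same mechanism was found numerically by Roux and Herrmann \cite{RH} in networks of conductors with random thresholds, and it is studied for yield stress fluids in porous media \cite{LDRT}. Smoothing of phase transitions by disorder has been proved for spin systems and for polymers pinned at an interface \cite{AW,GT}. We know of no such theorem for vortex filaments.

We prove one here, starting from \eqref{GL}, for fields of order $\La$.

\subsection{Main results}
We always assume that $a$ is a random field with values in $[b,1]$, stationary and ergodic under translations by $\Z^3$, and Lipschitz with a deterministic constant. This includes deterministic periodic functions. For a stationary field $F$ we write $\av F=\E\int_{[0,1]^3}F$.

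A pair of vector fields $(B,v)$ is \emph{admissible} if $B=\bar B+\curl\alpha$, where $\bar B\in\R^3$ and $\alpha,v$ are smooth stationary fields with deterministic bounds on themselves and on each derivative. We define
\begin{equation}\label{cell}
\begin{gathered}
f(\bar B)=\inf\Big\{\tfrac12\av{a|B+\curl v|+a|v|^2+|B|^2}\ :\ (B,v)\text{ admissible},\ \av B=\bar B\Big\},\\
P(H)=\sup_{\bar B\in\R^3}\big(H\cdot\bar B-f(\bar B)\big),\qquad \BB(H)=\nabla P(H).
\end{gathered}
\end{equation}
The function $f-\frac12|\cdot|^2$ is finite and convex, so $P$ is differentiable and $\BB$ is $1$-Lipschitz. Also $P\ge0=P(0)$.

We take for $\Omega$ an ellipsoid centered at the origin, the shape in which the magnetization is uniform. For $M\in\R^3$, the solution $\psi\in\dot H^1(\R^3)$ of $\diver(\nabla\psi+M\mathbf 1_\Omega)=0$ satisfies
\begin{equation}\label{demag}
\nabla\psi=-\sN M\quad\text{in }\Omega,\qquad \int_{\R^3}|\nabla\psi|^2=|\Omega|\,M\cdot\sN M,
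\end{equation}
where the classical demagnetizing matrix $\sN$ is symmetric, positive definite, and of trace one. Given $h\in\R^3$, the \emph{internal field} $H$ and the \emph{magnetization} $M$ are defined by
\begin{equation}\label{internal}
h=H+\sN M,\qquad M=\BB(H)-H .
\end{equation}
This reads $(\sN^{-1}-I)H+\nabla P(H)=\sN^{-1}h$. The left-hand side is Lipschitz and strongly monotone, so $h\mapsto H$ is well defined and bi-Lipschitz.

Our first result says that $\BB$ is the magnetization law of the material. Let $E_{\ep,L}$ be the minimum of \eqref{GL} when $H_\ex=0$.

\begin{theorem}\label{thm:law}
Let $h\in\R^3$ and $H_\ex=\La h$. Almost surely, as $\ep\to0$ and $L\to\infty$ at any relative rate,
\begin{equation}\label{limenergy}
\frac{\min GL_\ep-E_{\ep,L}}{\La^2|\Omega_L|}\longrightarrow \frac12|H|^2-P(H)-\frac12M\cdot\sN M,
\end{equation}
and global minimizers $(\su,A)$ satisfy
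$$
\La^{-1}(\curl A)(L\,\cdot)\rightharpoonup\BB(H)\ \text{ in }L^2(\Omega),\qquad
\La^{-1}\mu(\su,A)(L\,\cdot)\to\BB(H)\ \text{ in }\mathcal D'(\Omega).
$$
\end{theorem}

To locate the transition, let $d(x,y)$ be the least value of $\int_\ga a$ among paths from $x$ to $y$, and set
$$
\gamma(x)=\lim_{R\to\infty}\frac{\E\, d(0,Rx)}R,\qquad
\KK=\{H\in\R^3:\ 2H\cdot x\le\gamma(x)\ \text{for all }x\}.
$$
The norm $\gamma$ is the time constant of first-passage percolation, and plays the role of an effective line tension.

We say that $a$ has \emph{point disorder} if
\begin{equation}\label{disorder}
a(x)=q(x)\,m(x),\qquad m(x)=\sum_{k\in\Z^3}\xi_k\,w(x-k),
\end{equation}
where:
\begin{itemize}
\item $w\ge0$ is smooth, compactly supported in the open unit ball, and $\sum_kw(\cdot-k)=1$;
\item the $\xi_k$ are independent, with a common density $g$ compactly supported in $(0,1]$ and such that $\sqrt g\in H^1(\R)$;
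\item the \emph{background} $q$ is independent of $\xi$, stationary, ergodic, uniformly Lipschitz, and takes values in $[q_-,1]$ with $q_->0$.
\end{itemize}
We then let $\xi_-=\min\supp g$ and $b=q_-\xi_-$. The support of $g$ may be arbitrarily short, so the disorder may be arbitrarily weak. The background may be constant, or may describe a periodic array, columnar defects, or random inclusions. The lattice spacing is set to $1$ only to simplify notation.

The following is our main result.

\begin{theorem}\label{thm:onset}
We have $\BB(H)=0$ if and only if $H\in\KK$. If $t=\dist(H,\KK)\in(0,\frac12]$, the following hold with positive constants independent of $H$.
\begin{enumerate}
\item If $a$ has point disorder, then for every $\eta>0$,
$$|\BB(H)|\le C_\eta\,t^{\frac53-\eta}.$$
\item If $a$ has point disorder and $q$ is deterministic, then $|\BB(H)|\ge c\,t^5|\log t|^{-3}$.
\item If $a$ is deterministic and periodic, then $c\,t|\log t|^{-1}\le|\BB(H)|\le t$.
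\end{enumerate}
\end{theorem}

When $a$ is constant, Jensen's inequality gives $P(H)=\frac12(|H|-\frac a2)_+^2$, so $|\BB(H)|=t$. Statements (1) and (3) show that the exponent is changed by randomness and not by inhomogeneity alone.

The map $H\mapsto h$ is bi-Lipschitz and sends $\KK$ onto the convex body $(I-\sN)\KK$, which has $0$ in its interior. The two theorems therefore combine as follows.

\begin{corollary}
Let $\mathbf e$ be a unit vector, $H_\ex=\lambda|\log\ep|\mathbf e$ with $\lambda\ge0$, and
$$
\lambda_c=\frac1{2\mathrm R_\infty},\qquad \mathrm R_\infty=\max_{x\ne0}\frac{x\cdot(I-\sN)^{-1}\mathbf e}{\gamma(x)} .
$$
For global minimizers, the limit
$$
\mathcal B(\lambda)=\lim_{\ep\to0,\ L\to\infty}\frac1{|\log\ep|\,|\Omega_L|}\Big|\int_{\Omega_L}\curl A\Big|
$$
exists almost surely, and vanishes if and only if $\lambda\le\lambda_c$. For point disorder on a constant or periodic background,
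$$
(\lambda-\lambda_c)^{5+o(1)}\le\mathcal B(\lambda)\le(\lambda-\lambda_c)^{\frac53-o(1)}\qquad\text{as }\lambda\downarrow\lambda_c .
$$
The upper bound holds on every background. In particular, $\mathcal B'(\lambda_c)$ exists and equals $0$.
\end{corollary}

Let us make clear what is not proved. First, we do not find the exact exponent. A scaling argument in the manner of \cite{NL} suggests $1/(1-\zeta)$ in our regime, where $\zeta$ is the wandering exponent of geodesics. The numerical value $\zeta\approx0.62$ would give about $2.6$. Second, $\lambda_c\La$ is the field at which a positive density of vortices enters, and we do not claim that a large sample has no vortex at all below it. Third, we do not resolve fields within $o(\La)$ of the threshold, where flux quantization matters and to which the original prediction of \cite{NL} refers.

The idea behind (1) is as follows. Just above the threshold, flux can only follow paths that are optimal up to a small excess $\sigma\sim t$ per unit length. We show that the starting points of such paths occupy a volume fraction of about $\sigma^{2/3}$ at most. Squeezing the flux into so small a set has a large London energy, which limits the induction to about $t\cdot t^{2/3}$. To bound the volume fraction, we reveal the impurities in the order in which a front moving at speed $1/a$ meets them, and slightly lower those near the almost optimal continuations of a given point $x$. This barely changes the law of the medium. However, if a long almost optimal path starts at $x$, it attracts the optimal paths to a large region, and a counting argument shows that few points $x$ can do so.

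For exact geodesics on a lattice, the corresponding question is the highways and byways problem of Hammersley and Welsh \cite{HW}; see \cite{DEP} for the plane and \cite{Al2} for conditional results in higher dimensions. We do not use these results. Changing the measure only on an explored cluster is an idea from percolation theory \cite{AKN,DM}. Convex duality was used for mean-field vortex models in \cite{BS,BJOS2}. Our test configurations are modeled on Gaussian random sections of line bundles \cite{SZ}, and the proof of (2) uses a convergence rate of the type found in \cite{Ke,Al1}.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects preliminary results. Theorem~\ref{thm:law} is proved in Section~\ref{sec:law}. Section~\ref{sec:rare} contains the estimate on almost optimal paths. Sections~\ref{sec:upper} and~\ref{sec:lower} give the upper and lower bounds of Theorem~\ref{thm:onset}.

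\section{Some preliminaries}\label{sec:prelim}

We write $D(x,r)$ for closed balls, $D_k=D(k,1)$, and $\square_k=k+[-\frac12,\frac12)^3\subset D_k$. We let $\vartheta_\delta$ be a standard radial mollifier supported in $D(0,\delta)$. Paths are parametrized by arc length, and $\int_\ga a$ is called the \emph{cost} of $\ga$.

\subsection{Energy splitting and the weight}
Let $\rho_\ep$ be the positive solution of $-\ep^2\Delta\rho_\ep=\rho_\ep(a-\rho_\ep^2)$ in $\Omega_L$ with Neumann boundary condition. Then $b\le\rho_\ep^2\le1$, and the decoupling of Lassoued and Mironescu \cite{LM} (see \cite[Section 2]{DR}) gives
\begin{equation}\label{split}
GL_\ep(\rho_\ep u,A)=E_{\ep,L}+\int_{\Omega_L}e_\ep(u,A)+\frac12\int_{\R^3}|\curl A-H_\ex|^2,
\end{equation}
where $e_\ep(u,A)=\frac12\rho_\ep^2|\nabla_Au|^2+\frac1{4\ep^2}\rho_\ep^4(1-|u|^2)^2$. By truncation, minimizers satisfy $|\su|\le1$, so $|u|\le b^{-1/2}$.

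Uniformly in $L$ and in the realization of $a$,
\begin{equation}\label{rho}
|\rho_\ep^2(x_0)-a(x_0)|\le C\sqrt\ep\qquad\text{if }\dist(x_0,\R^3\setminus\Omega_L)\ge1 .
\end{equation}
Indeed, $\rho_\ep-|x-x_0|^2/\ep$ attains its maximum at an interior point $x_1$ with $|x_1-x_0|^2\le\ep$. There $\rho_\ep(\rho_\ep^2-a)\le6\ep$, so $\rho_\ep^2(x_0)\le\rho_\ep^2(x_1)\le a(x_0)+C\sqrt\ep$. The lower bound is symmetric.

\subsection{The dual cell problem}
\begin{lemma}\label{lem:dual}
For each $H\in\R^3$ there are stationary fields $X,Y$ such that $|X|\le a/2$, $\curl(X+Y)=0$, $\av{X+Y}=H$, $\av Y=\BB(H)$, and
$$\tfrac12\av{|Y|^2+a^{-1}|\curl X|^2}\le P(H).$$
\end{lemma}

\begin{proof}
The convex functional $\Phi(\mu,v,B)=\frac12\av{a|\mu|+a|v|^2+|B|^2}-H\cdot\av B$ is continuous on the space of stationary triples in $L^1\times L^2\times L^2$. Its infimum on the subspace of triples $(B+\curl v,v,B)$, with $(B,v)$ admissible, is $-P(H)$. By the Hahn--Banach theorem, there is a continuous linear form
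$$\av{X\cdot\mu+J\cdot v+(Y-H)\cdot B}$$
which vanishes on this subspace and is everywhere at most $\Phi+P(H)$. Optimizing pointwise gives $|X|\le a/2$ and $\frac12\av{|Y|^2+a^{-1}|J|^2}\le P(H)$. Varying $\bar B$, $\alpha$, and $v$ separately gives $\av{X+Y}=H$, $\curl(X+Y)=0$, and $\curl X=-J$.

Completing the squares, we find $\Phi\ge-P(H)+\frac12\av{|B-Y|^2}$ on the subspace. Hence $f(\bar B)-H\cdot\bar B+P(H)\ge\frac12|\bar B-\av Y|^2$. The left-hand side vanishes at $\bar B=\BB(H)$.
\end{proof}

\subsection{Geodesics}
We have $b|x-y|\le d(x,y)\le|x-y|$. By a \emph{geodesic} we mean a path of least cost between its endpoints. Comparison with a segment shows that the part of a geodesic between its first and last visits to a ball of radius $r$ has length at most $2r/b$. The subadditive ergodic theorem gives $d(Rz,Ry)/R\to\gamma(y-z)$ in $L^1$. Since these functions of $(z,y)$ are uniformly Lipschitz,
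\begin{equation}\label{shape}
\E\max_{y,z\in[-R,R]^3}|d(z,y)-\gamma(y-z)|=o(R).
\end{equation}
Note also that $D(0,b/2)\subset\KK$, and that $\gamma/2$ is the support function of $\KK$.

\subsection{Two probabilistic lemmas}
The first is a standard Peierls estimate.

\begin{lemma}\label{lem:peierls}
There are universal constants $p_0,c_0,C_0>0$ with the following property. Divide $\R^3$ into a grid of cubes of side $l$, each of which is bad with probability at most $p_0$. Assume that cubes at mutual distances at least $10l$ are bad independently. Given a cube and $r>0$, outside an event of probability at most $C_0e^{-c_0r/l}$, every path starting in that cube whose endpoints are at least $r$ apart spends length at least $c_0r$ in cubes that are not bad.
\end{lemma}

\begin{proof}
We may assume that $n=\lfloor r/2l\rfloor$ is large. Call a cube safe if neither it nor any of its $26$ neighbors is bad. The path meets a chain of $n$ distinct, consecutively adjacent cubes starting with the given one. There are at most $26^n$ such chains. For each of them, half of the cubes are unsafe with probability at most $2^n(27p_0)^{cn}$. For small $p_0$, a union bound shows that every chain has $n/2$ safe cubes, outside an event of probability $e^{-n}$. The path spends length at least $l$ in the block of $27$ cubes around each of these, and the blocks have bounded overlap.
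\end{proof}

The second is a form of the chain rule for the Hellinger distance; compare \cite{Ja}. Let $g$ be as in \eqref{disorder}. An \emph{exploration} of finitely many variables $\xi_k\in[\xi_-/2,1]$ reveals them one at a time. The next index, and whether it is \emph{marked}, are decided from the values already revealed. Let $N$ be the total number of marks.

Given $\xi$ and $s\in(0,\frac12]$, define $\xi'$ by running the exploration and supplying it with $\xi_k'=(1-s)\xi_k$ at marked indices and $\xi'_k=\xi_k$ at the others. Thus the marks used are those of the exploration of $\xi'$.

\begin{lemma}\label{lem:hellinger}
Let the $\xi_k$ be independent with density $g$, and assume that always $N\le s^{-2}$. Then, for every measurable set $\mathcal A$,
$$\PP(\xi'\in\mathcal A)\le2\PP(\xi\in\mathcal A)+Cs^2\,\E N(\xi),$$
where $C$ depends only on $g$, provided $s$ is small enough in terms of $g$.
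\end{lemma}

\begin{proof}
Let $g_s$ be the density of $(1-s)\xi_k$. Since $\sqrt g\in H^1$ has compact support, $\omega:=\int\sqrt{gg_s}=1-\frac12\|\sqrt g-\sqrt{g_s}\|_{L^2}^2\ge1-Cs^2$. Let $F$ and $F'$ be the densities of $\xi$ and $\xi'$. Then $F'$ is the product of $g_s$ over marked indices and of $g$ over the others. The function $\omega^{-N}\sqrt{FF'}$ is also a probability density, as it arises in the same way with $\sqrt{gg_s}/\omega$ in place of $g_s$. With $\Delta=\|\sqrt F-\sqrt{F'}\|_{L^2}$, and using $s^2N\le1$ twice,
\begin{align*}
\tfrac12\Delta^2=\int(\omega^{-N}-1)\sqrt{FF'}&\le Cs^2\int N\sqrt{FF'}\\
&\le Cs^2\big(\E N+\Delta(\E N^2)^{1/2}\big)\le Cs^2\E N+C\Delta(s^2\E N)^{1/2}.
\end{align*}
Hence $\Delta^2\le Cs^2\E N$. We conclude by integrating $F'\le2F+2(\sqrt{F'}-\sqrt F)^2$ over $\mathcal A$.
\end{proof}

\section{The magnetization law}\label{sec:law}
We first prove two energy bounds whose errors are proportional to the volume. This is what allows $\ep$ and $L$ to vary independently.

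\begin{lemma}\label{lem:ub}
Let $\mathcal W$ and $v$ be smooth vector fields on $\R^3$, with $v$ bounded and $\mu=\curl\mathcal W$ bounded in $C^1$. Let $A=\La(\mathcal W-v)$. There is $u\in H^1(\Omega_L,\C)$ with $|u|\le1$ and
$$
\La^{-2}\int_{\Omega_L}e_\ep(u,A)\le\frac12\int_{\Omega_L}\rho_\ep^2\big(|\mu|+|v|^2\big)+o_\ep(1)|\Omega_L|,
$$
where $o_\ep(1)$ depends only on $\ep$ and on the bounds for $v$ and $\mu$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Let $S=|\mu|^2I-\mu\otimes\mu$ and $\Sigma=\frac12(S+\delta^2I)^{1/2}$. Let $\phi(x,y)$ be the circulation of $\mathcal W$ along the segment from $y$ to $x$. With $z=x-y$,
$$\nabla_x\phi-\mathcal W(x)=\int_0^1t\,z\times\mu(y+tz)\,dt=\tfrac12z\times\mu(x)+O(|z|^2).$$
Define
$$k_x(y)=\det(\La\Sigma(x)/\pi)^{1/4}\exp\Big(-\frac\La2z\cdot\Sigma(x)z+i\La\phi(x,y)\Big).$$
Then $|k_x|^2$ is a Gaussian probability density with covariance $(2\La\Sigma(x))^{-1}$. For $\mathrm D=\nabla_x-i\La\mathcal W(x)$ we have
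$$\mathrm Dk_x=k_x\Big(-\La\Sigma(x)z+\frac{i\La}2z\times\mu(x)+O(1+\La|z|^2)\Big),$$
with constants depending on $\delta$. Consequently $c(x):=\int\mathrm Dk_x\,\overline{k_x}\,dy=O(1)$, and
$$\int|\mathrm Dk_x|^2dy=\La\Big(\frac12\tr\Sigma+\frac18\tr(S\Sigma^{-1})\Big)+O(\sqrt\La)\le\La(|\mu|+\delta)+O(\sqrt\La).$$

Let $\Psi(x)$ be the integral of $k_x$ against an auxiliary complex white noise. In this proof, $\E$ refers to that noise only. Almost surely $\Psi\in H^1(\Omega_L)$. At each point, $\Psi$ is a standard complex Gaussian and $\mathrm D\Psi=c\Psi+\Xi$. Here $\Xi$ is a circular complex Gaussian vector, independent of $\Psi$, with $\E|\Xi|^2\le\La(|\mu|+\delta)+O(\sqrt\La)$.

Take $u=\Psi/\max(|\Psi|,\ep)$. The event $|\Psi|\le\ep$ has probability at most $\ep^2$, and contributes $O(\La)$ to $\E e_\ep(u,A)$. On its complement, $|u|=1$ and $|\nabla_Au|=|\La v+\operatorname{Im}c+\operatorname{Im}(\Xi/\Psi)|$. The conditional expectation of $|\nabla_Au|^2$ given $\Psi(x)$ is then $|\La v+\operatorname{Im}c|^2+\E|\Xi|^2/(2|\Psi|^2)$. Since
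$$\E\big[|\Psi|^{-2}\mathbf 1_{|\Psi|>\ep}\big]=\int_{\ep^2}^\infty e^{-r}\frac{dr}r=2\La+O(1),$$
we obtain $\E e_\ep(u,A)\le\frac12\La^2\rho_\ep^2(|v|^2+|\mu|+\delta)+O(\La^{3/2})$. We integrate over $\Omega_L$, choose a realization whose energy is at most the mean, and let $\delta\to0$ slowly with $\ep$.
\end{proof}

For the lower bound we use the following result, contained in \cite[Theorems 2 and 3]{BJOS1} and the remark on localization given there. Let $u_\ep$ be uniformly bounded maps on an open ball, and assume that $\hat e_\ep=\frac12|\nabla u_\ep|^2+\frac b{4\ep^2}(1-|u_\ep|^2)^2$ has integral $O(\La^2)$. Then, along a subsequence, $(iu_\ep,\nabla u_\ep)/\La\rightharpoonup v_0$ in $L^2$, the distribution $\curl v_0$ is a finite measure, and
\begin{equation}\label{bjos}
\liminf\La^{-2}\int\zeta\hat e_\ep\ge\frac12\int\zeta\big(|\curl v_0|+|v_0|^2\big)
\end{equation}
for every continuous $\zeta\ge0$ with compact support.

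\begin{lemma}\label{lem:lb}
Let $X$ be a $C^2$ vector field with $|X|\le a/2$, supported at distance at least $4$ from $\R^3\setminus\Omega_L$. If $|u|\le b^{-1/2}$ and $\int_{\Omega_L}e_\ep(u,A)+|\curl A|^2\le C_1\La^2|\Omega_L|$, then
$$
\La^{-2}\int_{\Omega_L}e_\ep(u,A)\ge\int\Big(X\cdot\frac{\curl A}\La-\frac{|\curl X|^2}{2a}\Big)-o_\ep(1)|\Omega_L| .
$$
For given $C_1$ and a given bound on $\|X\|_{C^2}$, the error is uniform in $L$, $X$, $u$, $A$, and the realization of $a$.
\end{lemma}

\begin{proof}
Let $w_k=w(\cdot-k)$ be a partition of unity as in \eqref{disorder}, and let $\mathcal E_k=\La^{-2}\int_{D_k}e_\ep+|\curl A|^2$. Given $\delta>0$, we claim that for small $\ep$ and every $D_k$ meeting $\supp X$,
\begin{equation}\label{local}
\int w_k\frac{e_\ep}{\La^2}\ge\int w_k\Big(X\cdot\frac{\curl A}\La-\frac{|\curl X|^2}{2a}\Big)+\int(\nabla w_k\times X)\cdot\frac{j(u,A)}\La-\delta(1+\mathcal E_k).
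\end{equation}
The lemma follows by summation, since $\sum_k\nabla w_k=0$.

The two integrals on the right are at most $C\sqrt{\mathcal E_k}$, so \eqref{local} holds when $\mathcal E_k$ is large. Suppose that it fails along a sequence $\ep\to0$. Then $\mathcal E_k$ is bounded. We translate $k$ to $0$ and use the Coulomb gauge in the ball. After extraction, $a$ converges uniformly, $X$ converges in $C^1$, and $A/\La\to A_0$ weakly in $H^1$ and strongly in $L^2$. We keep the names $a$ and $X$ for the limits. By \eqref{rho}, $\rho_\ep^2\to a$ uniformly.

The result quoted above applies to $u$, and $j(u,A)/\La\rightharpoonup v:=v_0-A_0$. We expand $|\nabla_Au|^2$ and use \eqref{bjos}. The lower limit of the left-hand side of \eqref{local} is then at least
\begin{align*}
\frac12\int wa\big(|\curl v_0|+|v|^2\big)&\ge\int wX\cdot(\curl A_0+\curl v)+\frac12wa|v|^2\\
&=\int wX\cdot\curl A_0+(\nabla w\times X)\cdot v+w\Big(v\cdot\curl X+\frac a2|v|^2\Big).
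\end{align*}
The last bracket is at least $-|\curl X|^2/2a$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $\bar B=\BB(H)$, let $\psi$ be as in \eqref{demag}, and set $\psi_L=L\psi(\cdot/L)$. Let $\chi\in C_c^\infty(\Omega,[0,1])$ and $\chi_L=\chi(\cdot/L)$. By the ergodic theorem, an integrable stationary field $F$ satisfies $F(L\,\cdot)\rightharpoonup\av F$ in $L^1_{\mathrm{loc}}$ almost surely. All approximations below are taken along sequences, so this is applied to countably many fields.

\step1{Upper bound.} Let $(\bar B+\curl\alpha,v)$ be admissible. Choose $A$ with
$$\La^{-1}\curl A=h+\nabla\psi_L+M\mathbf 1_{\Omega_L}+\curl(\chi_L\alpha).$$
The right-hand side is divergence-free, and equals $\bar B+\curl(\chi_L\alpha)$ in $\Omega_L$. By \eqref{demag},
$$\int_{\R^3}|\La^{-1}\curl A-h|^2=|\Omega_L|\big(|M|^2-M\cdot\sN M\big)+\int|\curl(\chi_L\alpha)|^2 .$$
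We apply Lemma~\ref{lem:ub} with $\mathcal W=\frac12\bar B\times x+\chi_L\alpha+v$, and change gauge in $\Omega_L$ to match $A$. We use \eqref{split}, \eqref{rho}, and the ergodic theorem, then let $\chi\uparrow1$ and optimize over $\alpha$ and $v$. The upper limit of the left-hand side of \eqref{limenergy} is at most
$$f(\bar B)-\tfrac12|\bar B|^2+\tfrac12|M|^2-\tfrac12M\cdot\sN M .$$
This is the claimed value, because $f(\bar B)=H\cdot\bar B-P(H)$ and $M=\bar B-H$.

\step2{Lower bound.} Let $X,Y$ be given by Lemma~\ref{lem:dual}, and write $X+Y=H+\nabla\varphi$. Normalize $\varphi$ to have zero average on $\Omega_L$. Since $\av{\nabla\varphi}=0$, the ergodic and Rellich theorems give $\int_{\Omega_L}\varphi^2=o(L^5)$.

As $a$ is Lipschitz, $X_\delta=(1-C\delta)X*\vartheta_\delta$ satisfies $|X_\delta|\le a/2$. Moreover $\av{|X_\delta-X|^2+|\curl(X_\delta-X)|^2}\to0$ as $\delta\to0$. Set
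$$Z=\nabla\psi_L+\nabla(\chi_L\varphi)-\chi_LX_\delta .$$
Let $(\rho_\ep u,A)$ be a minimizer and $\beta=\La^{-1}\curl A$. Since $\beta-h\in L^2(\R^3)$ is divergence-free,
$$\frac12\int|\beta-h|^2=\frac12\int|\beta-h-Z|^2-\int\chi_LX_\delta\cdot(\beta-h)-\frac12\int|Z|^2 .$$
By Step 1, Lemma~\ref{lem:lb} applies with the field $\chi_LX_\delta$. Adding the two relations, we find
$$
\frac{\min GL_\ep-E_{\ep,L}}{\La^2}\ge\frac12\int|\beta-h-Z|^2+\int\Big(\chi_LX_\delta\cdot h-\frac{|\curl(\chi_LX_\delta)|^2}{2a}-\frac{|Z|^2}2\Big)-o(|\Omega_L|).
$$
We divide by $|\Omega_L|$, pass to the limit, and then let $\chi\uparrow1$ and $\delta\to0$. The second integral yields
$$\av X\cdot(h-\sN M)-\tfrac12\av{a^{-1}|\curl X|^2+|Y-H|^2}-\tfrac12M\cdot\sN M .$$
Since $h-\sN M=H$ and $\av X=H-\av Y$, this equals
$$\tfrac12|H|^2-\tfrac12\av{|Y|^2+a^{-1}|\curl X|^2}-\tfrac12M\cdot\sN M .$$
Lemma~\ref{lem:dual} and Step 1 now give \eqref{limenergy}.

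\step3{Induction and vorticity.} In the same limits, the average of $|h+Z-Y|^2$ over $\Omega_L$ tends to $0$. Since the two bounds match, the first integral above forces $\int_{\Omega_L}|\beta-Y|^2=o(|\Omega_L|)$. Thus $\beta(L\,\cdot)\rightharpoonup\av Y=\BB(H)$. Finally, $\La^{-1}j(\su,A)(L\,\cdot)$ is bounded in $L^2(\Omega)$, so $\La^{-1}(\curl j(\su,A))(L\,\cdot)$ is $O(1/L)$ in $H^{-1}(\Omega)$. This gives the limit of the vorticity.
\end{proof}

\section{Almost optimal paths are rare}\label{sec:rare}
In this section $a$ has point disorder. We fix $\eta\in(0,\frac13)$, a vector $p\in\R^3$, and a cube $Q=[-R,R]^3$ with $R$ an integer. We let $\sigma>0$ be small and set $\ell=\sigma^{-4/3}$. Constants, and the required smallness of $\sigma$, depend on $\eta$ and on the law of $(q,\xi)$ and $w$, but not on $p$ or $R$.

\subsection{Excess and gap}
Here $d$ denotes the least cost among paths in $Q$. Since $Q$ is convex, the elementary bounds on $d$ and on geodesics remain valid. Define
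\begin{equation}\label{U}
U(y)=\min_{z\in\partial Q}\big(p\cdot z+d(z,y)\big).
\end{equation}
A path realizing this minimum is \emph{optimal} for $y$. Along it, $U$ increases exactly by the cost. We have $|U(x)-U(y)|\le d(x,y)\le|x-y|$.

The \emph{excess} of a path $\ga$ from $x$ to $y$, and the \emph{gap}, are
$$\Ex(\ga)=U(x)+\int_\ga a-U(y),\qquad G_x(y)=U(x)+d(x,y)-U(y).$$
The excess is nonnegative and additive, and $G_x(y)$ is the least excess of a path from $x$ to $y$. By the triangle inequality, $G_x$ is nondecreasing along geodesics issuing from $x$, and nonincreasing along optimal paths.

We use finitely many tolerances and scales. Choose $J$ with $2^{-J}\le\eta$, and set
$$K_0=3,\quad K_{j+1}=2+\frac{2(K_j+3)}b,\qquad T_0=\frac1\sigma,\quad T_{j+1}=\frac b8\sigma^{-2/3}T_j^{1/2}.$$
Then $T_j$ is comparable to $\sigma^{-4/3+2^{-j}/3}$. For small $\sigma$ we have $2T_j\le T_{j+1}\le\ell$ for $0\le j\le J$.

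Let $\mathcal X$ be the set of lattice points at distance at least $4\ell$ from $\R^3\setminus Q$. For $x\in\mathcal X$, let $\mathcal A^j_x$ be the event that some path $\ga:[0,\ell]\to Q$ with $\ga(0)=x$ satisfies
\begin{equation}\label{event}
\Ex(\ga|_{[0,t]})\le K_j+\sigma t\quad\text{for }t\le\ell,\qquad G_x(\ga(t))\le K_j\quad\text{for }t\le T_j .
\end{equation}
For $T\le\ell$, we also define the volume
$$V_x(T)=\big|\{y\in D(x,3T):\ G_x(y)\le K_{J+1}\}\big| .$$

\subsection{A counting estimate}
We single out lattice points near which the cost can be lowered by a definite amount.

\begin{lemma}\label{lem:good}
There are constants $r_*,c_*>0$ and, for $x\in\Z^3$, events ``$x$ is good'' depending only on the $\xi_k$ with $|k-x|\le r_*+1$, such that the following hold.
\begin{enumerate}
\item Given $x\in\Z^3$ and $r>0$, outside an event of probability at most $Ce^{-cr}$, every path starting in $\square_x$ whose endpoints are at least $r$ apart spends length at least $c_*r$ in cubes $\square_y$ with $y$ good.
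\item For $r_*+2\le T\le\ell$, we have $\sum_{x\in\mathcal X}\E\big[\mathbf 1_{x\ \mathrm{good}}V_x(T)\big]\le CT|Q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\theta'>\xi_-$ with $27\,\PP(\xi_0<\theta')\le p_0$. Let $r_*$ be a large integer. Call $x$ good if every path in $D(x,r_*)$ from $x$ to $\partial D(x,r_*)$ spends length at least $c_0r_*$ in $\{m\ge\theta'\}$. We apply Lemma~\ref{lem:peierls} to the unit cubes, calling $\square_k$ bad if one of the $27$ variables that influence it is below $\theta'$. It shows that $x$ fails to be good with probability at most $C_0e^{-c_0r_*}$. For large $r_*$, the lemma then applies to blocks of side $r_*$, a block being bad if it contains a lattice point that is not good. This proves (1).

To prove (2), fix $x\in\mathcal X$ and $y\in Q$, and let $\theta\in(\xi_-,\theta')$. Replace the $\xi_k$ with $|k-x|\le r_*+1$ by independent copies. With a probability $\pi_*>0$, all the new values are at most $\theta$. Suppose that this happens, and that originally $x$ was good and $G_x(y)\le K_{J+1}$.

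Consider, in the original medium, an optimal path to $x$ followed by a geodesic from $x$ to $y$. This path spends length at most $4(r_*+2)/b$ in $D(x,r_*+2)$, where $a$ has increased by at most $\theta-\xi_-$. On a part of length at least $c_0r_*$, the function $a$ has decreased by at least $b(\theta'-\theta)$. We choose $\theta$ so close to $\xi_-$ that the cost drops by at least $cr_*$, and $r_*$ so large that $cr_*>K_{J+1}$. Then $U(y)$ has strictly decreased, so every new optimal path to $y$ meets $D(x,r_*+2)$. The new medium has the same law as the old one, whence
$$\pi_*\,\PP\big(x\text{ good},\ G_x(y)\le K_{J+1}\big)\le\PP\big(\text{every optimal path to $y$ meets }D(x,r_*+2)\big).$$
After its first visit to $D(y,4T)$, an optimal path to $y$ has length at most $CT$. It therefore meets at most $CT$ of the balls $D(x,r_*+2)$ with $|x-y|\le3T$. We sum over these $x$ and integrate over $y\in Q$.
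\end{proof}

\subsection{The main estimate}
Let
$$\Pi_j=\frac1{|Q|}\sum_{x\in\mathcal X}\PP\big(\mathcal A^j_x\cap\{x\text{ good}\}\big).$$

\begin{prop}\label{prop:rare}
For small $\sigma$, we have $\Pi_0\le C\sigma^{2/3-\eta}$.
\end{prop}

\begin{proof}
Fix $0\le j\le J$ and $x\in\mathcal X$. We write $K,K^+,T,T^+$ for $K_j,K_{j+1},T_j,T_{j+1}$, and set
$$s=\sigma^{1/3}T^{-1/2},\qquad W=bT/2,\qquad n=\lfloor s^{-2}\rfloor .$$
Then
\begin{equation}\label{params}
s^2T=\sigma^{2/3},\qquad \sigma T^+=sW/4,\qquad sW\to\infty\quad\text{as }\sigma\to0.
\end{equation}
We condition on $q$ and on the $\xi_k$ with $|k-x|\le r_*+1$. These determine whether $x$ is good.

\step1{The exploration.} In this step the variables may take any values in $[\xi_-/2,1]$, so that $b/2\le a\le1$. For each $k$ with $D_k\cap Q\neq\emptyset$, let $\tau_k=\min_{D_k\cap Q}U$. We reveal the variables in increasing order of $\tau_k$, breaking ties lexicographically. We mark $k$ if fewer than $n$ indices have been marked so far and
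\begin{itemize}
\item[(a)] $|k-x|>r_*+1$ and $0\le\tau_k-U(x)\le W$;
\item[(b)] there is $y\in Q$ with $|y-k|\le K^+-1$ and $d(x,y)\le\tau_k-U(x)$.
\end{itemize}

Let us check that this is an exploration. At a given stage, let $\tau$ be the least $\tau_k$ among unrevealed indices. It is the minimum of $p\cdot\ga(0)+\int_\ga a$ over paths from $\partial Q$ stopped at their first visit to an unrevealed ball, and so it is known. A path from $\partial Q$ for which this quantity is at most $\tau$ avoids the unrevealed balls before its endpoint. Hence the set $\{U\le\tau\}$ and the values of $U$ on it are known. This determines the next index and condition (a). If (a) holds, a path from $x$ of cost at most $\tau-U(x)$ also avoids the unrevealed balls before its endpoint, so (b) is determined as well.

We record two consequences of the rule. First,
\begin{equation}\label{marked}
k\text{ marked}\quad\Longrightarrow\quad D_k\subset D(x,3T)\cap\{G_x\le K^+\}.
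\end{equation}
Indeed, the point $y$ in (b) satisfies $|y-x|\le2W/b=T$, and for $z\in D_k$ we have $U(x)+d(x,z)\le\tau_k+K^+\le U(z)+K^+$. In particular,
\begin{equation}\label{NV}
N\le V_x(T).
\end{equation}
Second,
\begin{equation}\label{converse}
N<n,\quad\text{(a) holds},\quad\min_{D_k\cap Q}G_x\le K+1\quad\Longrightarrow\quad k\text{ marked}.
\end{equation}
To see this, let $z$ attain the minimum. Then $d(x,z)\le\tau_k-U(x)+K+3$. So a geodesic from $x$ to $z$ contains a point $y$ with $d(x,y)\le\tau_k-U(x)$ and $|y-z|\le2(K+3)/b$, which gives (b).

\step2{The modified medium.} Let $\xi'$ be as in Lemma~\ref{lem:hellinger}. Primes denote quantities computed with $\xi'$. In Steps 2 to 4, marks refer to the exploration of $\xi'$, and we subtract the same constant from $U$ and $U'$ so that $U'(x)=0$.

We have $(1-s)a\le a'\le a$, and $a'=a$ outside $\{0\le U'\le W+2\}$ by (a). Computing the $\xi$-cost of a $\xi'$-optimal path, we find
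$$0\le U-U'\le\frac s{1-s}\min(U'_+,W+2).$$
In particular $U(x)=0$, and
\begin{equation}\label{drop}
0\le U-U'\le s\min\Big(U_+,\frac{W+2}{1-s}\Big).
\end{equation}
If $U'(z)<U(z)$, a $\xi'$-optimal path to $z$ must meet a marked ball. Since $G'_x$ is nonincreasing along this path, \eqref{marked} yields
\begin{equation}\label{capture}
U'(z)<U(z)\quad\Longrightarrow\quad G'_x(z)\le K^+ .
\end{equation}
If instead $U'(z)=U(z)$, then $G'_x(z)\le G_x(z)$. Therefore
\begin{equation}\label{maxgap}
G'_x\le\max(G_x,K^+)\quad\text{in }Q.
\end{equation}

\step3{The region of small gap is fully modified.} Assume that $N(\xi')<n$. Let $r_1=r_*+4$ and
$$\mathcal Z=\{G_x\le K\}\cap\{r_1\le U\le W\}.$$
We claim that every $D_k$ meeting $\mathcal Z$ is marked, so that
\begin{equation}\label{full}
a'=(1-s)a\quad\text{on }\mathcal Z .
\end{equation}
If not, choose among the points of $\mathcal Z$ that lie in an unmarked ball one with least $U$. Call it $y$, and call the ball $D_k$.

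A $\xi$-geodesic from $x$ to $y$ lies in $\{G_x\le K\}$. Its points $z$ with $r_1+K\le d(x,z)<d(x,y)-K$ satisfy $r_1\le U(z)<U(y)$. They lie in $\mathcal Z$, and $a'=(1-s)a$ there by the choice of $y$. Hence
$$d'(x,y)\le(1-s)d(x,y)+s(r_1+2K).$$
By \eqref{drop}, $U'(y)\ge(1-s)U(y)$. Thus $G'_x(y)\le K+1$ for small $\sigma$. Moreover $|k-x|\ge U(y)-1>r_*+1$, and $0\le U'(y)-2\le\tau'_k\le U(y)\le W$. By \eqref{converse}, $k$ is marked. This contradiction proves the claim.

\step4{Effect on an almost optimal path.} Assume again that $N(\xi')<n$, and let $\ga$ satisfy \eqref{event} in the medium $\xi$. The part $\ga([0,T])$ lies in $\{G_x\le K\}$, and $U(\ga(T))\ge bT-K-\sigma T\ge W$. Crossing an interval of values of $U$ costs at least the length of that interval. So \eqref{full} gives, for all $t\le\ell$,
\begin{equation}\label{gain}
\int_{\ga|_{[0,t]}}(a-a')\ge s\big(\min(U(\ga(t))_+,W)-r_1\big),
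\end{equation}
and for $t\ge T$ the left-hand side is at least $s(W-r_1)$. By \eqref{drop}, \eqref{gain}, and \eqref{params},
$$\Ex'(\ga|_{[0,t]})-\Ex(\ga|_{[0,t]})=(U-U')(\ga(t))-\int_{\ga|_{[0,t]}}(a-a')\le sr_1+4s+2s^2W\le1 .$$
Since $\Ex'\ge0$, the same identity shows that, for $T\le t\le T^+$,
\begin{equation}\label{lead}
(U-U')(\ga(t))\ge s(W-r_1)-K-\sigma T^+\ge sW/2 .
\end{equation}
Hence $G'_x(\ga(t))\le K^+$ for all $t\le T^+$. This follows from \eqref{maxgap} when $t\le T$, and from \eqref{capture} when $t\ge T$. As $K+1\le K^+$, the event $\mathcal A^{j+1}_x$ holds for $\xi'$.

Next, $U-U'$ is $2$-Lipschitz. By \eqref{lead} and \eqref{capture}, $G'_x\le K^+$ on the open neighborhood of radius $sW/4$ of $\ga([T,2T])$, which is contained in $D(x,3T)$. The endpoints of this arc satisfy
$$|\ga(2T)-\ga(T)|\ge U(\ga(2T))-U(\ga(T))\ge bT-K-2\sigma T\ge bT/2 .$$
Slicing perpendicularly to the chord, we obtain $V'_x(T)\ge cs^2T^3$.

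\step5{Conclusion.} We have shown that if $\mathcal A^j_x$ holds for $\xi$, then $\xi'$ belongs to both events
$$\{N=n\}\cup\mathcal A^{j+1}_x\qquad\text{and}\qquad\{N=n\}\cup\{V_x(T)\ge cs^2T^3\}.$$
We apply Lemma~\ref{lem:hellinger} to the variables on which we have not conditioned, integrate over the event that $x$ is good, and sum over $x\in\mathcal X$. By \eqref{NV}, Markov's inequality, and Lemma~\ref{lem:good}(2),
$$\Pi_j\le2\Pi_{j+1}+Cs^2T,\qquad \Pi_j\le\frac C{s^2T^2}+Cs^2T .$$
Recall that $s^2T=\sigma^{2/3}$. We use the first inequality for $j<J$ and the second for $j=J$, and find
$$\Pi_0\le C\sigma^{2/3}+C\sigma^{-2/3}T_J^{-1}\le C\sigma^{2/3-\eta}.$$
This concludes the proof.
\end{proof}

\section{Upper bound for the induction}\label{sec:upper}
In this section we prove that $\BB=0$ on $\KK$, and statement (1) of Theorem~\ref{thm:onset}.

\begin{proof}
Let $p\in2\KK$, and let $U$ be given by \eqref{U}. Fix an admissible pair $(B,v)$ with mean induction $\bar B$. The field $\mu=B+\curl v$ is bounded and divergence-free, and $\av\mu=\bar B$.

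\step1{No induction in $\KK$.} This step does not use point disorder. By \eqref{shape} and the definition of $\KK$, we have $\E\max_{y\in\partial Q}|U(y)-p\cdot y|=o(R)$. Let $\widehat U$ be any Lipschitz function with $|\widehat U-U|$ bounded independently of $R$. The divergence theorem gives
\begin{equation}\label{flux}
\frac1{|Q|}\E\int_Q\nabla\widehat U\cdot\mu\longrightarrow p\cdot\bar B\qquad\text{as }R\to\infty.
\end{equation}
Taking $\widehat U=U$ and using $|\nabla U|\le a$, we get $\av{a|\mu|}\ge p\cdot\bar B$. Hence $P(p/2)=0$. Since $P\ge0$, it follows that $\BB=0$ on $\KK$.

\step2{Every path pays an excess or visits a small set.} Assume now that $a$ has point disorder. Let $\mathcal S$ be the union of the cubes $\square_x$ meeting $Q$ for which one of the following holds:
\begin{itemize}
\item $x\notin\mathcal X$;
\item $x\in\mathcal X$ is good and $\mathcal A^0_x$ occurs;
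\item $x$ is within distance $\ell+2$ of a lattice point at which the conclusion of Lemma~\ref{lem:good}(1) fails for $r=b\ell/2$.
\end{itemize}
By mollifying the indicator of a neighborhood of $\mathcal S$, we obtain a smooth $\chi$ with $\mathbf 1_{\mathcal S}\le\chi\le1$, $|\nabla\chi|\le C$, and $|\supp\chi|\le C|\mathcal S|$. The third case has probability at most $C\ell^3e^{-c\ell}$. So Proposition~\ref{prop:rare} gives
\begin{equation}\label{small}
\E|\supp\chi|\le C\sigma^{2/3-\eta}|Q|+C\ell R^2 .
\end{equation}
Let $\kappa=c_*b/4$, where we may assume $c_*\le1$. We claim that every path $\ga$ in $Q$ of length $2\ell$ satisfies
\begin{equation}\label{pay}
\Ex(\ga)+\sigma\int_\ga\chi\ge\kappa\sigma\ell .
\end{equation}

We may assume that $\Ex(\ga)\le\kappa\sigma\ell$. Then $|\ga(\ell)-\ga(0)|\ge b\ell-\Ex(\ga)\ge b\ell/2$. Thus either the first half of $\ga$ lies in $\mathcal S$, in which case \eqref{pay} holds, or it spends length at least $2\kappa\ell$ in cubes with good centers.

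By the rising sun lemma, all $t_0\in[0,\ell]$ outside a set of measure $\kappa\ell$ satisfy $\Ex(\ga|_{[t_0,t_0+t]})\le\sigma t$ for every $t\le\ell$. Take such a $t_0$, and suppose that $\ga(t_0)\in\square_x$ with $x$ good. If $x\in\mathcal X$, the segment from $x$ to $\ga(t_0)$ has excess at most $2$, and continuing it along $\ga$ shows that $\mathcal A^0_x$ occurs. So $\ga(t_0)\in\mathcal S$, whether or not $x\in\mathcal X$. Hence $\ga$ spends length at least $\kappa\ell$ in $\mathcal S$, which proves \eqref{pay}.

\step3{An improved calibration.} Set $\delta=\kappa\sigma/2$ and $\widehat a=a+\sigma\chi-\delta\ge b/2$. Cut any path in $Q$ from $z$ to $y$ into pieces of length $2\ell$ and a remainder. By \eqref{pay},
$$\int_\ga\widehat a\ge U(y)-U(z)-\ell .$$
Let $\widehat U(y)$ be the infimum of $U(z)+\int_\ga\widehat a$ over all $z\in Q$ and all such paths. Then $U-\ell\le\widehat U\le U$, and
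$$|\nabla\widehat U|\le\widehat a\le a\,(1-\delta+\sigma\chi/b).$$
It follows that the field $(1+\delta-\sigma\chi/b)\nabla\widehat U$ has modulus at most $a$. Therefore
$$\int_Qa|\mu|\ge(1+\delta)\int_Q\nabla\widehat U\cdot\mu-\frac\sigma b\int_Q\chi\nabla\widehat U\cdot(B+\curl v).$$
Since $\curl(\chi\nabla\widehat U)=\nabla\chi\times\nabla\widehat U$, an integration by parts bounds the last integral by
$$C\int_{Q\cap\supp\chi}(|B|+|v|)+C\|v\|_\infty R^2 .$$
We take expectations, divide by $|Q|$, and let $R\to\infty$. By \eqref{flux}, \eqref{small}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{key}
\av{a|\mu|}\ge(1+\delta)\,p\cdot\bar B-C\sigma^{\frac43-\frac\eta2}\av{|B|^2+|v|^2}^{1/2}.
\end{equation}

\step4{Conclusion.} Inequality \eqref{key} holds for all admissible pairs and all $p\in2\KK$. Inserting it in \eqref{cell} and using Young's inequality, we obtain
$$P\le C\sigma^{\frac83-\eta}\quad\text{on }(1+\kappa\sigma/2)\KK .$$
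As $\KK$ is convex and contains $D(0,b/2)$, this set contains all points within distance $\kappa b\sigma/4$ of $\KK$. Hence $P\le C\dist(\cdot,\KK)^{8/3-\eta}$ near $\KK$. For small $t=\dist(H,\KK)$, convexity and $P\ge0$ give
$$t|\BB(H)|\le\max_{D(H,t)}P\le Ct^{\frac83-\eta}.$$
For the remaining values of $t$ we use $|\BB(H)|\le t$, which holds because $\BB$ is $1$-Lipschitz and vanishes on $\KK$.
\end{proof}

\section{Lower bound for the induction}\label{sec:lower}
We now complete the proof of Theorem~\ref{thm:onset}, by constructing test fields whose vorticity follows geodesics.

\begin{proof}
Let $t=\dist(H,\KK)>0$ and $p=2H$. Since $\gamma/2$ is the support function of $\KK$, there is a unit vector $\mathbf x$ with
\begin{equation}\label{direction}
p\cdot\mathbf x-\gamma(\mathbf x)\ge2t .
\end{equation}

\step1{Test fields.} Fix $z\in\Z^3\setminus\{0\}$. Select measurably a geodesic $\ga_0$ in $\R^3$ from $0$ to $z$, and let $\ga_k$ be the geodesic from $k$ to $k+z$ obtained from it by stationarity. The vector measure $\nu=\sum_k\ga_k$ is stationary and divergence-free, with mean $z$. Let $\mathfrak n$ be the sum of the length measures of the $\ga_k$. Then $\av{a\,\mathfrak n}=\E\,d(0,z)$ and $\av{\mathfrak n}\le|z|/b$.

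Let $\mathcal N$ be a deterministic bound for the number of the $\ga_k$ that meet a ball of radius $2$. We may always take $\mathcal N=C|z|^3$. If $a$ is deterministic, the $\ga_k$ are translates of one path, and we may take $\mathcal N=C|z|$. In either case, $\mathfrak n(D(y,r))\le C\mathcal Nr$ for $r\le2$.

For $\delta\in(0,\frac12]$, let $F$ be the smooth radial field with $\diver F=\vartheta_\delta-\vartheta_1$. It is supported in $D(0,1)$, and $|F(x)|\le C(\delta+|x|)^{-2}$. Define
$$B=\nu*\vartheta_1,\qquad v(x)=\int d\nu(y)\times F(x-y).$$
Since $\diver\nu=0$, we have $B+\curl v=\nu*\vartheta_\delta$.

The pair $(B,v)$ is admissible. Indeed, $\ga_k$ minus the segment from $k$ to $k+z$ bounds a cone of bounded area and diameter, and the mollified sum of these cones is a stationary potential for the difference. The mollified sum of the segments is periodic and divergence-free, so it is $z$ plus the curl of a smooth periodic field.

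Since $a$ is Lipschitz, $\av{a|B+\curl v|}\le\E\,d(0,z)+C\delta|z|$. The kernel $|F|*|F|+\vartheta_1*\vartheta_1$ is supported in $D(0,2)$ and bounded by $C/(\delta+|y|)$. Hence
$$\av{|v|^2+|B|^2}\le C\av{\mathfrak n}\,\mathcal N|\log\delta|\le C|z|\,\mathcal N|\log\delta| .$$
Suppose that $\mathfrak g:=p\cdot z-\E\,d(0,z)\ge c\,t|z|$. We take $\delta=c'\min(t,\frac12)$ with $c'$ small, test \eqref{cell} with positive multiples of $(B,v)$, and optimize the multiple. This gives
\begin{equation}\label{test}
P(H)\ge\frac{c\,\mathfrak g^2}{|z|\,\mathcal N\,|\log\delta|}.
\end{equation}

\step2{The threshold and the periodic case.} By \eqref{direction}, there is $z\in\Z^3\setminus\{0\}$ with $\mathfrak g\ge t|z|$. So $P(H)>0$. As $P$ is convex and vanishes on $\KK$,
\begin{equation}\label{slope}
|\BB(H)|\ge P(H)/t>0 .
\end{equation}
This proves the first assertion of the theorem. If $a$ is deterministic and $t\le\frac12$, then \eqref{test} with $\mathcal N=C|z|$ gives $P(H)\ge c\,t^2/|\log t|$. Statement (3) follows.

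\step3{A short favorable vector.} Assume that $a$ has point disorder, $q$ is deterministic, and $t\le\frac12$. Let $T=C_2t^{-2}|\log t|$ with $C_2$ large. We claim that
\begin{equation}\label{short}
\mathfrak g_T:=\max_{z\in\Z^3,\ |z|\le T+2}\big(p\cdot z-\E\,d(0,z)\big)\ge b\,tT .
\end{equation}

For $|z|\le T+2$, the quantity $d(k,k+z)$ is a concave function of the variables within distance $CT$ of $k$. It is $C\sqrt T$-Lipschitz for the Euclidean norm, because a geodesic has length at most $CT$ and spends length at most $2/b$ in each unit ball. Talagrand's inequality \cite{Ta} states that a convex $1$-Lipschitz function of independent variables in $[0,1]$ deviates from its mean by more than $r$ with probability at most $Ce^{-cr^2}$.

Divide $\R^3$ into blocks of side $T$. For a block $\mathfrak b$, let $Z_{\mathfrak b}$ be the maximum of $|d(k,k+z)-\E\,d(0,z)|$ over lattice points $k\in\mathfrak b$ and $|z|\le T+2$. Then
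$$\PP(Z_{\mathfrak b}>r)\le CT^6e^{-cr^2/T}.$$
The blocks split into a bounded number of classes, within each of which the $Z_{\mathfrak b}$ are independent. By H\"older's inequality, for every family $\mathcal F$ of at most $n$ blocks,
\begin{equation}\label{animal}
\E\exp\Big(\frac c{\sqrt{T\log T}}\sum_{\mathfrak b\in\mathcal F}Z_{\mathfrak b}\Big)\le2^n .
\end{equation}

Follow a geodesic from $0$ to $R\mathbf x$, and cut it each time it first reaches distance $T$ from the previous cut. Let $k_0=0,k_1,\dots,k_I$ be lattice points nearest to the cuts. Each piece costs at least $bT$. Hence $I\le R/(bT)$, and each block contains a bounded number of the $k_i$. The blocks containing the $k_i$ form one of at most $C^{R/T}$ families. By \eqref{animal} and Jensen's inequality, the expected sum of $Z_{\mathfrak b}$ over this family is at most $C(R/T)\sqrt{T\log T}$.

Now $d(0,R\mathbf x)\ge\sum_id(k_i,k_{i+1})-2I$, $|k_I-R\mathbf x|\le T+1$, and $\mathfrak g_T\ge0$. We take expectations, divide by $R$, and let $R\to\infty$, to find
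$$\gamma(\mathbf x)\ge p\cdot\mathbf x-\frac{\mathfrak g_T}{bT}-C\sqrt{\frac{\log T}T}.$$
The last term is at most $t$ in absolute value if $C_2$ is large. Together with \eqref{direction}, this proves \eqref{short}.

\step4{Conclusion.} We apply \eqref{test} to a maximizer $z$ in \eqref{short}, with $\mathcal N=CT^3$. This yields
$$P(H)\ge\frac{c\,t^2T^2}{T^4|\log t|}\ge\frac{c\,t^6}{|\log t|^3}.$$
Statement (2) follows from \eqref{slope}, and Theorem~\ref{thm:onset} is proved.
\end{proof}

\end{document}
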